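\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\GL}{\mathrm{GL}}
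\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Rep}{\mathrm{Rep}}

\begin{document}

\title[Denominators of motivic Donaldson--Thomas invariants]{Denominators of\\ motivic Donaldson--Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integrality conjecture for Donaldson--Thomas invariants of quivers with potential is a theorem after Hodge realization, but it has remained open in the Grothendieck ring of varieties. We prove that it is false in that ring. It fails in dimension $2$ for a Sklyanin potential, and it fails for some potential on every quiver with one vertex and at least two loops. Moreover, for every prime power $q$, the class of $\bbP^{q-1}$ is the exact denominator of a Donaldson--Thomas invariant. The obstruction counts, modulo a prime, the multiplicity of a fixed integral Hodge structure in the cohomology of a variety.
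\end{abstract}

\maketitle

\section{Introduction}
Let $K_0\Var$ be the Grothendieck ring of complex varieties, $K_0^{\hat\mu}\Var$ its monodromic version, and $\bbL$ the class of the affine line. Consider the localizations
$$\cM:=K_0\Var[\bbL^{-1}],\qquad \cS:=\cM[(\bbL^n-1)^{-1}\,|\,n\geq1],$$
and define $\cM^{\hat\mu}$ and $\cS^{\hat\mu}$ in the same way. We call an element of $\cS^{\hat\mu}$ {\em integral} if it lies in the image of $\cM^{\hat\mu}$. The theory of Kontsevich and Soibelman \cite{KS1,KS2} attaches to a symmetric quiver with potential, and to a dimension vector $d$, a {\em motivic Donaldson--Thomas invariant} $\Omega_d\in\cS^{\hat\mu}$; see \S\ref{sub:DT}. These invariants are extracted from classes of quotient stacks, so their definition involves many denominators. This article is concerned with whether the denominators cancel:

\smallskip

{\em Question: Is $\Omega_d$ integral for every symmetric quiver with potential and every $d$?}

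\smallskip

\noindent
The {\em motivic integrality conjecture} predicts that it is. Davison and Meinhardt state the conjecture in \cite[Conj.~6.5]{DM2}, in a relative form over the coarse moduli space which implies the above form by pushing forward to a point. They point out that it is known in the classical realizations and open in the Grothendieck ring. For the realizations, see \cite[Thm.~10]{KS2} and \cite{DM3}. In the Grothendieck ring itself, the answer is positive for the zero potential \cite{Efimov1,MR}, for the one-loop quiver with any potential \cite{DM1}, and for affine $3$-space, the conifold and some of their quantizations \cite{BBS,MMNS,CMPS}. We show that in general the answer is negative.

\subsection*{Statement of results - quivers with potential}
Let $c$ be a complex number with $c^3\notin\{0,1,-8\}$. Consider the three-loop quiver with the Sklyanin potential
$$W_c:=xyz+xzy+\tfrac{c}{3}(x^3+y^3+z^3)\,,$$
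whose Donaldson--Thomas series has been studied in \cite{CMPS,LeBruyn}, and the smooth plane cubic
$$D:=\big(c(t_1^3+t_2^3+t_3^3)=(c^3+2)t_1t_2t_3\big)\subset\bbP^2\,.$$
We write $u\mapsto\overline{u}$ for the retraction $\cS^{\hat\mu}\to\cS$ which divides out the monodromy; see Lemma \ref{lem:bar}.

\begin{theorem}\label{thm:Sklyanin}
Let $\Omega_2$ be the invariant of dimension $2$ of the potential $W_c$.
\begin{itemize}
\item[(i)] There is a connected \'etale double cover $\widetilde{D}\to D$ such that
$$\overline{\bbL^{1/2}\Omega_2}=\bbL^2+\frac{[D]-[\widetilde{D}]}{\bbL+1}\,.$$
\item[(ii)] If $D$ has no complex multiplication, then $\Omega_2$ is not integral.
\end{itemize}
\end{theorem}

The curves $D$ and $\widetilde{D}$ are isogenous, so the fraction in item (i) disappears under the usual Hodge realization. It can be seen by keeping track of the lattice $H^1(D,\bbZ)$.

\begin{example}[An explicit counterexample]
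The cubic $t_1^3+t_2^3+t_3^3=3\lambda t_1t_2t_3$ has $j$-invariant $\big(3\lambda(\lambda^3+8)/(\lambda^3-1)\big)^3$. Hence item (ii) applies to all but countably many $c$. For $c=2$ we have $\lambda=5/3$ and $j(D)=(1705/98)^3$, which is not an algebraic integer. So $xyz+xzy+\frac23(x^3+y^3+z^3)$ violates the conjecture.
\end{example}

The next result shows that the one-loop theorem of \cite{DM1} does not extend to any other loop quiver. Given two loops $x$ and $y$, put
\begin{equation}\label{eq:potential}
z:=[x,y],\quad \delta:=4z^2,\quad \xi:=-[x,z]^2,\quad \eta:=-[y,z]^2,\qquad W:=x\big(\eta\delta-(\xi-\delta)(\xi-3\delta)\big)\,.
\end{equation}

\begin{theorem}\label{thm:loops}
Consider the quiver with one vertex and $g\geq2$ loops.
\begin{itemize}
\item[(i)] For the potential \eqref{eq:potential} in the first two loops, $\Omega_2$ is not integral.
\item[(ii)] For the zero potential, the relative invariant of dimension $2$, which is a class over the coarse moduli space, is not integral.
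\end{itemize}
\end{theorem}

\begin{remark}[Relative integrality]
Meinhardt and Reineke \cite{MR} proved relative integrality for the zero potential pointwise, after extending residue fields. They doubted that the extensions could be avoided, because the space of simple representations is a twisted $\PGL_d$-bundle over its quotient. Item (ii) confirms their doubt, and the same twisting underlies item (i). In \cite[\S6]{DM2} the conjecture is reduced to relative integrality for the zero potential together with a ``$\lambda$-conjecture'' on vanishing cycles. We make no claim about the latter.
\end{remark}

The failure is not confined to dimension $2$ or to the denominator $\bbL+1$:

\begin{theorem}\label{thm:denominators}
Let $q>1$ be a prime power and $d$ a positive multiple of $q$. There is a one-vertex quiver with potential such that $\Omega_e=0$ for $e<d$ and such that, for every polynomial $N$ with integer coefficients,
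$$N(\bbL)\,\Omega_d\ \text{is integral}\quad\Leftrightarrow\quad 1+\bbL+\cdots+\bbL^{q-1}\ \text{divides}\ N(\bbL)\,.$$
\end{theorem}

Consequently, the conjecture fails in every dimension $d\geq2$. It also remains false after inverting any single non-zero polynomial in $\bbL$, as one sees by taking for $q$ a large prime.

\subsection*{Statement of results - gerbes on K3 surfaces}
When all objects are stable and their moduli space is smooth, the moduli stack is a $\bbG_m$-gerbe $\cG$, and the invariant is $(\bbL-1)[\cG]$ up to a power of $\bbL^{1/2}$. Given a projective K3 surface $S$, let $T(S)$ be its transcendental lattice. For a very general $S$, the only Hodge endomorphisms of $T(S)$ are the integers.

\begin{theorem}\label{thm:K3}
Let $S$ be a projective K3 surface with $\End(T(S))=\bbZ$ and let $\cG\to S$ be a $\bbG_m$-gerbe. Then $(\bbL-1)[\cG]$ is integral if and only if $\cG$ is trivial.
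\end{theorem}

\begin{example}[Fine moduli spaces]
Let $S$ be as above, $v$ a primitive isotropic Mukai vector of positive rank, and $M$ the moduli space of stable sheaves of class $v$ for a generic polarization. By Mukai \cite{Mukai}, $M$ is a K3 surface with $T(M)_\bbQ\simeq T(S)_\bbQ$. The moduli stack $\mathfrak{M}$ is a $\bbG_m$-gerbe over $M$. Hence $(\bbL-1)[\mathfrak{M}]$ is integral if and only if $M$ is a fine moduli space.
\end{example}

\begin{remark}[Earlier techniques]
Ekedahl \cite{Ekedahl2} showed that a torsor $P\to X$ under a connected non-special group $G$ can have $[P]\neq[G][X]$. What we need is a failure of divisibility, rather than of one equality. Integral Hodge structures were used as a motivic measure by Ekedahl \cite{Ekedahl1} and Efimov \cite{Efimov2}. Counting direct summands modulo a prime and modulo the radical is the device by which Tabuada \cite[\S3]{Tabuada} recovers even Clifford algebras from Grothendieck classes. In \S\ref{sec:measure} we apply it to Hodge structures, where the grading by weight makes it possible to locate poles in $\bbL$.
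\end{remark}

\section{Preliminaries}
The base field is $\bbC$, and we put $\Lambda:=\bbZ[\bbL^{\pm1},(\bbL^n-1)^{-1}\,|\,n\geq1]$. By \cite[Thm.~1.2]{Ekedahl1}, $\cS$ is the Grothendieck ring of algebraic stacks of finite type with affine stabilizers. In this ring, a vector bundle of rank $r$ multiplies the class of its base by $\bbL^r$, and the quotient stack of $X$ by $\GL_d$ has class $[X]/[\GL_d]$.

\subsection{Monodromic classes}
We follow \cite[\S\S2--4]{DM1}. The group $K_0^{\hat\mu}\Var$ is generated by varieties with a good action of some $\mu_n$. The relations are the scissor relations and $[V]=\bbL^r[Y]$ for every equivariant vector bundle $V\to Y$ of rank $r$. Given a $\bbG_m$-variety $X$ and a function $f$ on $X$ which is homogeneous of degree $e>0$, put
$$[X,f]:=[f^{-1}(0)]-[f^{-1}(1)]\,,$$
where $\mu_e$ acts trivially on the first term and through $\bbG_m$ on the second. The product and the $\lambda$-operations $\sigma^n$ are characterized by the following formulas, for functions of the same degree:
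$$[X,f]\cdot[X',f']=[X\times X',f\boxplus f'],\qquad \sigma^n[X,f]=[\Sym^nX,f\boxplus\cdots\boxplus f]\,.$$
Multiplication by a class with trivial action is the ordinary product. The operations $\sigma^n$ extend to $\cS^{\hat\mu}$ and satisfy
\begin{equation}\label{eq:sigma}
\sigma^2(u+u')=\sigma^2(u)+uu'+\sigma^2(u'),\qquad \sigma^2(\bbL u)=\bbL^2\sigma^2(u)\,.
\end{equation}
The class $\bbL^{1/2}:=[\bbA^1,x^2]$ is a square root of $\bbL$ with $\sigma^2(\bbL^{1/2})=0$. It is a unit of $\cM^{\hat\mu}$, so multiplying by it does not affect integrality. If one adjoins such a square root formally instead, the resulting rings map to ours, and non-integrality in our sense implies non-integrality there.

\begin{lemma}\label{lem:bar}
There is an $\cS$-linear retraction $\cS^{\hat\mu}\to\cS$, $u\mapsto\overline{u}$, such that
$$\overline{[X,f]}=\frac{\bbL[f^{-1}(0)]-[X]}{\bbL-1}\,.$$
If $u$ is integral, then $(\bbL-1)\overline{u}$ lies in the image of $\cM$.
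\end{lemma}
\begin{proof}
For a $\mu_n$-variety $Y$, put $\pi[Y]:=[(Y\times\bbG_m)/\mu_n]$, where $\zeta\cdot(y,\lambda)=(\zeta y,\zeta^{-1}\lambda)$. This does not change when $n$ is replaced by a multiple, and it respects the scissor relations. The action is free, so equivariant vector bundles descend and $\pi$ respects the remaining relations. Hence $\pi$ is an $\cM$-linear map $\cM^{\hat\mu}\to\cM$. It is multiplication by $\bbL-1$ on classes with trivial action, and $\pi[f^{-1}(1)]=[X\setminus f^{-1}(0)]$. Localize $\pi$ and put $\overline{u}:=\pi(u)/(\bbL-1)$.
\end{proof}

\subsection{Donaldson--Thomas invariants}\label{sub:DT}
Given a function $f$ on a smooth variety $X$, let $\Phi(f)\in\cM^{\hat\mu}$ be the integral over $X$ of its motivic vanishing cycle, normalized so that $\Phi(0)=[X]$. The following result is all that we use about it:

\begin{theorem}[{see \cite[Thm.~1.3]{DM1}}]\label{thm:DM}
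Let $X=\bbA^r\times Z$, with $Z$ smooth, and let $f$ be homogeneous of positive degree for the scaling of $\bbA^r$. Then $\Phi(f)=[X,f]$.
\end{theorem}

When $f$ is linear on $\bbA^r$, the two fibers cancel over the points where $f(-,z)\neq0$, and we obtain
\begin{equation}\label{eq:reduction}
\Phi(f)=\bbL^r\,[\{z\in Z\,|\,f(-,z)=0\}]\,.
\end{equation}

A potential $W$ on the $g$-loop quiver is a linear combination of cyclic words in the loops. It defines a function $f_d:=\Tr\,W$ on $\mathrm{M}_d(\bbC)^g$. The invariants $\Omega_d$ are defined by
\begin{equation}\label{eq:DT}
A_d:=\bbL^{-(g-1)d^2/2}\,\frac{\Phi(f_d)}{[\GL_d]},\qquad \sum_{d\geq0}A_dt^d=\prod_{d\geq1}\ \sum_{n\geq0}\sigma^n\Big(\frac{\Omega_d}{\bbL^{1/2}-\bbL^{-1/2}}\Big)t^{nd}\,.
\end{equation}
The relative invariants are defined by the same formulas over the coarse moduli spaces; see \cite{MR,DM2}.

\begin{lemma}\label{lem:Omega2}
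With $\kappa:=\bbL^{-(g-1)/2}\Phi(f_1)$, we have
$$\bbL^{1/2}\Omega_2=\frac{\bbL^{1-2g}\Phi(f_2)-\kappa^2-(\bbL-1)\sigma^2(\kappa)}{\bbL^2-1}\,.$$
\end{lemma}
\begin{proof}
The coefficient of $t^2$ in \eqref{eq:DT} gives $\bbL^{1/2}\Omega_2=(\bbL-1)(A_2-\sigma^2(A_1))$. Applying \eqref{eq:sigma} to the equality $\bbL A_1=\kappa+A_1$, we get $(\bbL^2-1)\sigma^2(A_1)=\sigma^2(\kappa)+\kappa^2/(\bbL-1)$. Finally, $[\GL_2]=\bbL(\bbL-1)(\bbL^2-1)$.
\end{proof}

\subsection{Conics and gerbes}
Let $C\to B$ be a family of plane conics over a smooth irreducible curve. Suppose that it has exactly $k$ singular fibers, each a pair of distinct lines. By Tsen's theorem, $C$ is a trivial $\bbP^1$-bundle over a dense open subset of $B$. Hence
\begin{equation}\label{eq:conics}
[C]=(\bbL+1)[B]+k\bbL\,.
\end{equation}

Let $\cA$ be an Azumaya algebra of degree $n$ on a variety, $\SB(\cA)$ its Severi--Brauer scheme, and $\cG$ its gerbe of splittings. Up to isomorphism, $\cG$ depends only on the Brauer class of $\cA$. It carries a tautological vector bundle of rank $n$, and the complement of the zero section is $\SB(\cA)$. Hence
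\begin{equation}\label{eq:gerbe}
(\bbL^n-1)[\cG]=[\SB(\cA)]\,.
\end{equation}

\section{Multiplicity measure}\label{sec:measure}
All integral Hodge structures below are taken modulo torsion. Fix a prime $p$ and a polarizable integral Hodge structure $T$, of weight $w$ and rank at least $2$, with $\End(T)=\bbZ$. Then $T_\bbQ$ is simple and is not of Tate type.

Given an integral Hodge structure $H$ of weight $w$, let $H_T$ be the intersection of $H$ with the sum of all the copies of $T_\bbQ$ in $H_\bbQ$. Define $m(H)$ to be the rank of the composition pairing
$$\Hom(T,H_T)/p\ \times\ \Hom(H_T,T)/p\longrightarrow\End(T)/p=\bbF_p\,.$$
In other words, $m(H)$ is the multiplicity of $T$ in $H_T$ modulo $p$ and modulo the radical.

\begin{theorem}\label{thm:measure}
There is a $\Lambda$-linear map $\phi\colon\cS\to\bbQ(\bbL)$ such that, for every smooth projective variety $X$,
$$\phi[X]=\sum_{j}m\big(H^{w+2j}(X,\bbZ)(j)\big)\,\bbL^j\,.$$
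It vanishes on $\Lambda$. If $u\in\cS^{\hat\mu}$ is integral, then $\phi(\overline{u})$ has no pole in $\bbC\setminus\{0,1\}$.
\end{theorem}
\begin{proof}
We have $(H\oplus H')_T=H_T\oplus H'_T$, and the pairing of a direct sum is the orthogonal sum of the pairings. So $m$ is additive. Let $X'$ be the blow-up of $X$ along a smooth center $Z$, with exceptional divisor $Z'$. The blow-up and projective bundle formulas \cite[\S7.3.3]{Voisin} give isomorphisms of integral Hodge structures
$$H^i(X',\bbZ)\oplus H^i(Z,\bbZ)\simeq H^i(X,\bbZ)\oplus H^i(Z',\bbZ)\,.$$
By Bittner's presentation \cite[Thm.~3.1]{Bittner}, $K_0\Var$ is generated by the smooth projective varieties subject to $[\emptyset]=0$ and $[X']-[Z']=[X]-[Z]$. The displayed formula therefore defines an additive map $K_0\Var\to\bbZ[\bbL^{\pm1}]$. It is $\bbZ[\bbL]$-linear because $\phi[X\times\bbP^1]=(1+\bbL)\phi[X]$, so it extends to $\cS$. It sends the point to $0$, and it sends $\cM$ into $\bbZ[\bbL^{\pm1}]$. The last claim now follows from Lemma \ref{lem:bar}.
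\end{proof}

\begin{lemma}\label{lem:cyclic}
Let $T'\subseteq T$ be a sublattice such that $T/T'$ is cyclic of order $r$. Then $m(T')=1$ if $p\nmid r$, and $m(T')=0$ otherwise.
\end{lemma}
\begin{proof}
All morphisms between $T$ and $T'$ are rational scalars. We have $\Hom(T,T')=r\bbZ$. Since $T$ has rank at least $2$, the sublattice $T'$ contains a primitive vector of $T$, so $\Hom(T',T)=\bbZ$. The pairing is therefore multiplication by $r$ on $\bbF_p$.
\end{proof}

\begin{corollary}[Isogenies]\label{cor:isogeny}
Let $\widetilde{D}\to D$ be a connected \'etale double cover of a genus one curve without complex multiplication. For $T=H^1(D,\bbZ)$ and $p=2$, we have $\phi[D]=1$ and $\phi[\widetilde{D}]=0$.
\end{corollary}
\begin{proof}
Push-forward identifies $H^1(\widetilde{D},\bbZ)$ with a sublattice of index $2$ of $T$.
\end{proof}

The next computation uses the description of the cohomology of a Severi--Brauer scheme by a $B$-field, as in \cite[\S5]{dJP}.

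\begin{proposition}[Gerbes]\label{prop:gerbe}
Let $S$ be a projective K3 surface with $\End(T(S))=\bbZ$, and take $T=T(S)$. Let $\cG$ be a $\bbG_m$-gerbe with class $\alpha\in\mathrm{Br}(S)$, and let $q$ be the largest power of $p$ dividing the order of $\alpha$. For every non-empty open subset $Y\subseteq S$, we have
$$\phi[\cG_{|Y}]=\frac{1}{\bbL^q-1}\,.$$
\end{proposition}
\begin{proof}
By Tsen's theorem, $\cG$ is trivial on each piece of some stratification of $S\setminus Y$. The cohomology of curves and points contains no twist of $T_\bbQ$. So we may assume that $Y=S$.

Represent $\alpha$ by an Azumaya algebra of degree $n$, and let $X\to S$ be its Severi--Brauer scheme. The base and the fibers have no odd cohomology, so the Leray spectral sequence degenerates. Hence there is a class $h\in H^2(X,\bbZ)$ which restricts to the hyperplane class on the fibers, and $1,h,\ldots,h^{n-1}$ is a basis of $H^\ast(X,\bbZ)$ over $H^\ast(S,\bbZ)$. The rational Hodge class $\theta:=-c_1(\omega_{X/S})/n$ has the same restriction to the fibers. Thus $\theta=h-B$ for some $B\in H^2(S,\bbQ)$. Define $\beta\colon T\to\bbQ/\bbZ$ by $\beta(t):=(t\cdot B)$.

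We claim that $\beta$ and $\alpha$ have the same order. Since $H^2(S,\bbZ)$ is unimodular and $T$ is the orthogonal complement of $\mathrm{NS}(S)$, we have $j\beta=0$ if and only if $jB\in H^2(S,\bbZ)+\mathrm{NS}(S)_\bbQ$. This means that $jh-\gamma$ is a Hodge class for some $\gamma\in H^2(S,\bbZ)$. By the Lefschetz $(1,1)$-theorem, it means that $X$ carries a line bundle of degree $j$ on the fibers, and this holds if and only if $j\alpha=0$. The claim follows.

The decomposition $H^\ast(X,\bbQ)=\bigoplus_{j=0}^{n-1}H^\ast(S,\bbQ)\theta^j$ respects Hodge structures. Hence the $T_\bbQ$-isotypic part of $H^{2+2j}(X,\bbQ)(j)$ is $T_\bbQ\theta^j$ for $0\leq j<n$, and it is zero for all other $j$. For $t\in T_\bbQ$ we have
$$t\,\theta^j=t\,h^j-j\,(t\cdot B)\,[\mathrm{pt}]\,h^{j-1}\,.$$
This class lies in $H^\ast(X,\bbZ)$ if and only if $t\in T$ and $j\beta(t)=0$. So $H^{2+2j}(X,\bbZ)(j)_T\simeq\ker(j\beta)$. The quotient $T/\ker(j\beta)$ is cyclic, and its order is that of $j\alpha$, which is prime to $p$ if and only if $q$ divides $j$. Note that $q$ divides $n$, because $n\alpha=0$. By Lemma \ref{lem:cyclic},
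$$\phi[X]=1+\bbL^q+\cdots+\bbL^{n-q}=\frac{\bbL^n-1}{\bbL^q-1}\,.$$
We conclude by \eqref{eq:gerbe}.
\end{proof}

\section{Proof of Theorem \ref{thm:Sklyanin}}
\noindent
{\bf Proof of item (i).} In dimension $1$ the trace of $W_c$ is the cubic form
$$F(t):=2t_1t_2t_3+\tfrac{c}{3}(t_1^3+t_2^3+t_3^3)\,.$$
Let $E\subset\bbP^2$ be its zero locus, and let $H_t$ be the symmetric bilinear form given by its Hessian matrix:
$$H_t=2\begin{bmatrix}ct_1&t_3&t_2\\ t_3&ct_2&t_1\\ t_2&t_1&ct_3\end{bmatrix},\qquad \det H_t=8\big((c^3+2)t_1t_2t_3-c(t_1^3+t_2^3+t_3^3)\big)\,.$$
Since $c^3\notin\{0,1,-8\}$, the curves $E$ and $D=(\det H_t=0)$ are distinct smooth members of the Hesse pencil. They meet in its nine base points. Since $D$ is smooth, $H_t$ has rank exactly $2$ at every point of $D$.

Let $\cK\subset\cO_D^{\oplus3}$ be the kernel of $H$ along $D$, and put $V:=\cO_D^{\oplus3}/\cK$. Then $V$ has rank $2$ and carries a non-degenerate symmetric form with values in $\cO_D(1)$. Its isotropic lines form an \'etale double cover $\widetilde{D}\to D$.

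\begin{lemma}
The curve $\widetilde{D}$ is connected.
\end{lemma}
\begin{proof}
Otherwise $V$ is the sum of two isotropic line bundles whose product is $\cO_D(1)$. Then $\cK\simeq(\det V)^{-1}\simeq\cO_D(-1)$. So there is a non-zero vector $k(t)$ of linear forms such that $H_tk(t)$ vanishes on $D$. The entries of $H_tk(t)$ are quadratic forms, so they vanish identically. This contradicts $\det H_t\neq0$.
\end{proof}

On $\bbA^3\times\bbA^3$, with coordinates $(t,n)$, consider the cubic form
$$G(t,n):=F(t+n)+F(t-n)=2F(t)+H_t(n,n)\,.$$
Put $a:=[\bbA^3,F]$. Then $a^2=[\bbA^6,G]$ and $\sigma^2(a)=[\bbA^6/\iota,G]$, where $\iota(t,n):=(t,-n)$. By Theorem \ref{thm:DM} and Lemma \ref{lem:Omega2}, applied with $g=3$ and $\kappa=\bbL^{-1}a$, we have
\begin{equation}\label{eq:Sk-Omega}
\bbL^{1/2}\Omega_2=\frac{\bbL^{-3}\Phi(f_2)-a^2-(\bbL-1)\sigma^2(a)}{\bbL^2(\bbL^2-1)}\,.
\end{equation}

\begin{lemma}\label{lem:f2}
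We have $\bbL^{-3}\,\overline{\Phi(f_2)}=\overline{a^2}+(\bbL-1)\bbL^2\big([D]-[\widetilde{D}]+9\bbL\big)+(\bbL^3-1)\bbL^3$.
\end{lemma}
\begin{proof}
Write the three matrices as $t_i+N_i$, where $N_i=\left[\begin{smallmatrix}n_i&u_i\\ v_i&-n_i\end{smallmatrix}\right]$. Each $N_iN_j+N_jN_i$ is a scalar, so the part of $f_2$ of degree $3$ in the $N_i$ vanishes. So does the part of degree $1$. Since $\Tr(N_iN_j)=2n_in_j+u_iv_j+u_jv_i$, we obtain
$$f_2=G(t,n)+H_t(u,v)\,.$$
By Theorem \ref{thm:DM}, $\Phi(f_2)=[\bbA^{12},f_2]$. We evaluate the formula of Lemma \ref{lem:bar} stratum by stratum.

Where $H_t(u,-)\neq0$, the equation $f_2=0$ defines an affine plane in the variables $v$, so this locus contributes $0$. Elsewhere $v$ is free and $u$ lies in the kernel of $H_t$. This kernel has dimension $3$ at $t=0$, dimension $1$ on the punctured cone $\widehat{D}$ over $D$, and dimension $0$ at all other points. Therefore
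\begin{equation}\label{eq:strata}
\bbL^{-3}\,\overline{\Phi(f_2)}=\overline{[\bbA^6,G]}+(\bbL-1)\,\overline{[\widehat{D}\times\bbA^3,G]}+(\bbL^3-1)\bbL^3\,.
\end{equation}

Let $Y$ be the zero locus of $G$ in $\widehat{D}\times\bbA^3$. Locally on $D$, choose a section $t_0$ of $\widehat{D}\to D$ and write $t=\lambda t_0$. Then $Y$ is given by $\lambda\neq0$ and
$$2\lambda^2F(t_0)+H_{t_0}(n,n)=0\,.$$
This equation depends only on $\lambda$ and on the image of $n$ in $V$. It defines a family of plane conics $C\subset\bbP(\cO_D(-1)\oplus V)$. The singular fibers of $C$ are pairs of distinct lines over the nine points of $D\cap E$, and the locus $\lambda=0$ in $C$ is $\widetilde{D}$. Accounting for the scaling and for the kernel $\cK$, and using \eqref{eq:conics}, we get
$$[Y]=(\bbL-1)\bbL\big([C]-[\widetilde{D}]\big)=(\bbL-1)\bbL\big((\bbL+1)[D]+9\bbL-[\widetilde{D}]\big)\,.$$
Hence
$$\overline{[\widehat{D}\times\bbA^3,G]}=\frac{\bbL[Y]-(\bbL-1)\bbL^3[D]}{\bbL-1}=\bbL^2\big([D]-[\widetilde{D}]+9\bbL\big)\,.$$
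Substitute this into \eqref{eq:strata}.
\end{proof}

\begin{lemma}\label{lem:sym}
We have $\overline{\sigma^2(a)}=10\,\bbL^3$.
\end{lemma}
\begin{proof}
For $n\neq0$, write $n=\lambda n_0$, where the first non-zero coordinate of $n_0$ is $1$, and put $s:=\lambda^2$. Then $(t,n_0,s)\in\bbA^3\times\bbP^2\times\bbG_m$ are piecewise coordinates on the part $n\neq0$ of $\bbA^6/\iota$. In particular $[\bbA^6/\iota]=\bbL^6$.

Let $Z$ be the zero locus of $G$ in $\bbA^6/\iota$. Its part $n=0$ is the affine cone over $E$, whose class is $\gamma:=1+(\bbL-1)[E]$. Its part $n\neq0$ is given by $2F(t)+sH_t(n_0,n_0)=0$. Let $B_1$ and $B_2$ be the subvarieties of $\bbA^3\times\bbP^2$ defined by $F(t)=0$ and by $H_t(n_0,n_0)=0$, respectively. The equation has one solution $s\in\bbG_m$ outside $B_1\cup B_2$. It holds for all $s$ on $B_1\cap B_2$, and it has no solution elsewhere. So
$$[Z]=\gamma+\bbL^3[\bbP^2]-[B_1]-[B_2]+\bbL[B_1\cap B_2]\,.$$

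We have $[B_1]=\gamma[\bbP^2]$. Since $E$ is smooth, $H_t(n_0,n_0)=2\sum_it_i\,\partial_iF(n_0)$ is a non-zero linear form in $t$, so $[B_2]=\bbL^2[\bbP^2]$. The conics $H_t(n_0,n_0)=0$, for $t\in E$, are smooth except for nine pairs of distinct lines. Separating $t=0$ and using \eqref{eq:conics}, we get
$$[B_1\cap B_2]=[\bbP^2]+(\bbL-1)\big((\bbL+1)[E]+9\bbL\big)\,.$$
The terms involving $[E]$ cancel, leaving $[Z]=\bbL^5+10\bbL^2(\bbL-1)$. By Lemma \ref{lem:bar}, $\overline{\sigma^2(a)}=(\bbL[Z]-\bbL^6)/(\bbL-1)=10\bbL^3$.
\end{proof}

Now insert Lemmas \ref{lem:f2} and \ref{lem:sym} into \eqref{eq:Sk-Omega}. The class $\overline{a^2}$ cancels, and we obtain
$$\overline{\bbL^{1/2}\Omega_2}=\frac{[D]-[\widetilde{D}]+9\bbL+\bbL(\bbL^2+\bbL+1)-10\bbL}{\bbL+1}=\bbL^2+\frac{[D]-[\widetilde{D}]}{\bbL+1}\,.$$

\medskip

\noindent
{\bf Proof of item (ii).} Take $T=H^1(D,\bbZ)$ and $p=2$. By item (i) and Corollary \ref{cor:isogeny},
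$$\phi\big(\overline{\bbL^{1/2}\Omega_2}\big)=\frac{1}{\bbL+1}\,.$$
This has a pole at $\bbL=-1$, so $\Omega_2$ is not integral by Theorem \ref{thm:measure}. \qed

\section{Proof of Theorem \ref{thm:loops}}
Put $P(a):=(a-1)(a-3)$. In this section, $D$ and $\widetilde{D}$ denote the smooth projective models of the genus one curves $b^2=aP(a)$ and $k^2=P(n^2)$. The map $(n,k)\mapsto(n^2,nk)$ is a double cover $\widetilde{D}\to D$, and it is \'etale because both curves have genus one. The invariant $j(D)=2^6\cdot7^3/3^2$ is not an algebraic integer, so $D$ has no complex multiplication. We use the measure $\phi$ of Corollary \ref{cor:isogeny}.

Given traceless $2\times2$ matrices $X$ and $Y$, define scalars $a$, $a'$, $b$ and $\Delta$ by
$$X^2=a,\qquad Y^2=a',\qquad XY+YX=2b,\qquad \Delta:=[X,Y]^2=4(b^2-aa')\,.$$
Let $Z_0$ and $Z_1$ be the subvarieties of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ defined by $\Delta=0$ and by $a'=P(a)$, respectively.

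\begin{lemma}\label{lem:Z}
We have $\phi[Z_0]=\phi[Z_1]=0$ and $\phi[Z_0\cap Z_1]=\bbL^2-\bbL$.
\end{lemma}
\begin{proof}
Let $B$ be a variety with a regular function $a$, and let $\widetilde{B}\subset B\times\bbA^1$ be defined by $n^2=a$. The square of $\left[\begin{smallmatrix}n&u\\ v&-n\end{smallmatrix}\right]$ is $n^2+uv$. Separating $u\neq0$ from $u=0$, we get
\begin{equation}\label{eq:ternary}
[\{(\beta,X)\in B\times\mathfrak{sl}_2\,|\,X^2=a(\beta)\}]=(\bbL^2-\bbL)[B]+\bbL[\widetilde{B}]\,.
\end{equation}
Apply \eqref{eq:ternary} first to $Y$, and then to $X$ over the conic $k^2=P(a)$. This gives $[Z_1]\equiv\bbL^2[\widetilde{D}]$ modulo $\bbZ[\bbL]$. Hence $\phi[Z_1]=0$.

Consider the part $a=0$ of $Z_0$. There $b=0$. So either $X=0$, or $X$ is a non-zero nilpotent matrix and $Y$ lies in its Borel subalgebra. This part has class $\bbL^3+(\bbL^2-1)\bbL^2$. Its intersection with $Z_1$, on which $Y^2=3$, has class $\bbL^2+\bbL+2\bbL(\bbL^2-1)$. Both classes lie in $\bbZ[\bbL]$.

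On the part $a\neq0$ of $Z_0$, write $Y=(b/a)X+Y'$. Then $Y'$ anticommutes with $X$, and the condition $\Delta=0$ becomes $Y'^2=0$. Let $B$ be a subvariety of $\bbG_m\times\bbA^1$, and consider the pairs in $Z_0$ with $(a,b)\in B$. Those with $Y'=0$ have class \eqref{eq:ternary}. The non-zero nilpotent matrices $Y'$ have class $\bbL^2-1$. For such a $Y'$, the matrix $X$ lies in the Borel subalgebra of $Y'$, so it is given by its eigenvalue $n$ on $\ker Y'$, which satisfies $n^2=a$, and by one free coordinate. The pairs with $Y'\neq0$ thus have class $(\bbL^2-1)\bbL[\widetilde{B}]$. The total is
$$(\bbL^2-\bbL)[B]+\bbL^3[\widetilde{B}]\,.$$
For $Z_0$, both $B$ and $\widetilde{B}$ are isomorphic to $\bbG_m\times\bbA^1$, so $\phi[Z_0]=0$. For $Z_0\cap Z_1$, the condition on $(a,b)$ is $b^2=aP(a)$. Then $B$ and $\widetilde{B}$ are dense open subsets of $D$ and $\widetilde{D}$, so $\phi[Z_0\cap Z_1]=\bbL^2-\bbL$.
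\end{proof}

\noindent
{\bf Proof of item (i).} Commutators vanish in dimension $1$, so $f_1=0$ and $\kappa=\bbL^{(g+1)/2}$. Hence $\kappa^2$ and $\sigma^2(\kappa)$ lie in $\bbZ[\bbL]$.

In dimension $2$, write $x=s+X$ and $y=s'+Y$, with $s,s'$ scalars and $X,Y$ traceless. Then $z=[X,Y]$ anticommutes with $X$ and with $Y$. So $[x,z]=2Xz$ and $[y,z]=2Yz$, and the elements in \eqref{eq:potential} act as the scalars $\delta=4\Delta$, $\xi=a\delta$ and $\eta=a'\delta$. It follows that
$$f_2=32\,s\,\Delta^2\big(a'-P(a)\big)\,.$$
This function is linear in $s$, and it does not depend on $s'$ or on the other $g-2$ matrices. By \eqref{eq:reduction}, $\Phi(f_2)=\bbL^{4g-6}[Z_0\cup Z_1]$. Lemmas \ref{lem:Omega2} and \ref{lem:Z} now give
$$\phi\big(\overline{\bbL^{1/2}\Omega_2}\big)=-\frac{\bbL^{2g-5}(\bbL^2-\bbL)}{\bbL^2-1}=-\frac{\bbL^{2g-4}}{\bbL+1}\,.$$
By Theorem \ref{thm:measure}, $\Omega_2$ is not integral.

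\medskip

\noindent
{\bf Proof of item (ii).} Let $U\to M^{s}$ be the $\PGL_2$-torsor of simple representations of dimension $2$ over their moduli space. The relative class $\sigma^2(A_1)$ is supported on direct sums. So the restriction of the relative invariant to $M^{s}$ is $[U\to M^{s}]/[\PGL_2]$, up to a power of $\bbL^{1/2}$.

Embed $Z_1\setminus Z_0$ into the space of representations by setting the other $g-2$ matrices to zero. These representations are simple, because $[X,Y]$ is invertible. They form the preimage in $U$ of a locally closed subvariety of $M^{s}$. Restricting to a subvariety and pushing forward to a point both preserve integrality. If the relative invariant were integral, then $[Z_1\setminus Z_0]/[\PGL_2]$ would be integral as well. By Lemma \ref{lem:Z}, however, the value of $\phi$ on this class is
$$-\frac{\bbL^2-\bbL}{\bbL^3-\bbL}=-\frac{1}{\bbL+1}\,,$$
which contradicts Theorem \ref{thm:measure}. \qed

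\section{Proof of Theorems \ref{thm:denominators} and \ref{thm:K3}}
\noindent
{\bf Proof of Theorem \ref{thm:K3}.} If $\cG$ is trivial, then $(\bbL-1)[\cG]=[S]$. Otherwise, choose a prime $p$ dividing the order of its Brauer class. By Proposition \ref{prop:gerbe}, $\phi((\bbL-1)[\cG])=(\bbL-1)/(\bbL^q-1)$ with $q>1$. This has a pole at every non-trivial $q$-th root of unity, and we conclude by Theorem \ref{thm:measure}. \qed

\medskip

\noindent
{\bf Proof of Theorem \ref{thm:denominators}.} Let $p$ be the prime dividing $q$, and let $S$ be a projective K3 surface with $\End(T(S))=\bbZ$. Since $\mathrm{Br}(S)\simeq\Hom(T(S),\bbQ/\bbZ)$ (see \cite[Ch.~18]{Huybrechts}), there is a class $\alpha$ of order $q$. Let $\cG$ be its gerbe. By de Jong \cite{deJong}, the index and the order of a Brauer class over $\bbC(S)$ coincide. Hence $\alpha$ is represented by an Azumaya algebra $\cA_0$ of degree $q$ on some non-empty affine open subset $Y\subset S$. Put $\cA:=\mathrm{M}_{d/q}(\cA_0)$ and $R:=\Gamma(Y,\cA)$.

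The algebra $R$ is a finitely presented module over its center $\cO(Y)$. So it has a finite presentation $R=\bbC\langle x_1,\ldots,x_k\rangle/(r_1,\ldots,r_l)$. Consider the quiver with loops $x_1,\ldots,x_k,y_1,\ldots,y_l$ and the potential
$$W:=y_1r_1+\cdots+y_lr_l\,.$$
The function $f_e$ is linear in the $y_i$, and it vanishes identically in them exactly when all the $r_i$ vanish. By \eqref{eq:reduction}, $\Phi(f_e)=\bbL^{le^2}[\Rep_e(R)]$, where $\Rep_e(R)$ is the variety of homomorphisms $R\to\mathrm{M}_e(\bbC)$.

By Schur's lemma, a finite-dimensional simple $R$-module is a module over a fiber of $\cA$, so it has dimension $d$. Hence $\Rep_e(R)$ is empty for $0<e<d$, and every representation of dimension $d$ is simple. Let $I\to Y$ be the $\PGL_d$-torsor of isomorphisms $\cA\simeq\mathrm{M}_d$. The natural morphism $I\to\Rep_d(R)$ is then bijective, so the two varieties have the same class. The quotient stack of $I$ by $\GL_d$ is the gerbe of splittings of $\cA$, which is $\cG_{|Y}$. It now follows from \eqref{eq:DT} that $\Omega_e=0$ for $e<d$ and that
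$$\Omega_d=\bbL^{j/2}(\bbL-1)[\cG_{|Y}]\qquad\text{for some integer }j\,.$$

By \eqref{eq:gerbe}, $(1+\bbL+\cdots+\bbL^{q-1})\,\Omega_d=\bbL^{j/2}[\SB(\cA_0)]$, which is integral. Conversely, suppose that $N(\bbL)\Omega_d$ is integral. By Proposition \ref{prop:gerbe},
$$\phi\big(\bbL^{-j/2}N(\bbL)\,\Omega_d\big)=\frac{N(\bbL)}{1+\bbL+\cdots+\bbL^{q-1}}\,.$$
By Theorem \ref{thm:measure}, this function has no pole at a non-trivial $q$-th root of unity. Its denominator is monic, so it divides $N(\bbL)$ in $\bbZ[\bbL]$. \qed

\begin{thebibliography}{00}

\bibitem{BBS} K.~Behrend, J.~Bryan and B.~Szendr\H{o}i, {\em Motivic degree zero Donaldson--Thomas invariants}. Invent. Math. {\bf 192} (2013), 111--160.

\bibitem{Bittner} F.~Bittner, {\em The universal Euler characteristic for varieties of characteristic zero}. Compos. Math. {\bf 140} (2004), 1011--1032.

\bibitem{CMPS} A.~Cazzaniga, A.~Morrison, B.~Pym and B.~Szendr\H{o}i, {\em Motivic Donaldson--Thomas invariants of some quantized threefolds}. arXiv:1510.08116.

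\bibitem{DM1} B.~Davison and S.~Meinhardt, {\em Motivic DT-invariants for the one loop quiver with potential}. Geom. Topol. {\bf 19} (2015), 2535--2555. Numbering as in arXiv:1108.5956.

\bibitem{DM2} \bysame, {\em Donaldson--Thomas theory for categories of homological dimension one with potential}. arXiv:1512.08898.

\bibitem{DM3} \bysame, {\em Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}. Invent. Math. {\bf 221} (2020), 777--871.

\bibitem{Efimov1} A.~I.~Efimov, {\em Cohomological Hall algebra of a symmetric quiver}. Compos. Math. {\bf 148} (2012), 1133--1146.

\bibitem{Efimov2} \bysame, {\em Some remarks on L-equivalence of algebraic varieties}. Selecta Math. {\bf 24} (2018), 3753--3762.

\bibitem{Ekedahl1} T.~Ekedahl, {\em The Grothendieck group of algebraic stacks}. arXiv:0903.3143.

\bibitem{Ekedahl2} \bysame, {\em Approximating classifying spaces by smooth projective varieties}. arXiv:0905.1538.

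\bibitem{Huybrechts} D.~Huybrechts, {\em Lectures on K3 surfaces}. Cambridge University Press, 2016.

\bibitem{deJong} A.~J.~de Jong, {\em The period-index problem for the Brauer group of an algebraic surface}. Duke Math. J. {\bf 123} (2004), 71--94.

\bibitem{dJP} A.~J.~de Jong and A.~Perry, {\em The period-index problem and Hodge theory}. arXiv:2212.12971.

\bibitem{KS1} M.~Kontsevich and Y.~Soibelman, {\em Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}. arXiv:0811.2435.

\bibitem{KS2} \bysame, {\em Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}. Commun. Number Theory Phys. {\bf 5} (2011), 231--352.

\bibitem{LeBruyn} L.~Le Bruyn, {\em The superpotential $XYZ+XZY+\frac{c}{3}(X^3+Y^3+Z^3)$}. arXiv:1705.03243.

\bibitem{MR} S.~Meinhardt and M.~Reineke, {\em Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}. J. Reine Angew. Math. {\bf 754} (2019), 143--178.

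\bibitem{MMNS} A.~Morrison, S.~Mozgovoy, K.~Nagao and B.~Szendr\H{o}i, {\em Motivic Donaldson--Thomas invariants of the conifold and the refined topological vertex}. Adv. Math. {\bf 230} (2012), 2065--2093.

\bibitem{Mukai} S.~Mukai, {\em On the moduli space of bundles on K3 surfaces I}. Vector bundles on algebraic varieties (Bombay, 1984), Tata Institute of Fundamental Research, 1987, 341--413.

\bibitem{Tabuada} G.~Tabuada, {\em Grothendieck classes of quadrics and involution varieties}. arXiv preprint, 2022.

\bibitem{Voisin} C.~Voisin, {\em Hodge theory and complex algebraic geometry I}. Cambridge University Press, 2002.

\end{thebibliography}
\end{document}
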